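\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage[left=2.5cm,right=2.5cm,top=2cm,bottom=2cm]{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\cl}{\operatorname{cl}}
\newcommand{\scl}{\operatorname{scl}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\FSym}{\operatorname{FSym}}
\newcommand{\RC}{\mathrm{RC}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}

\begin{document}

\title{The full spectrum of stable commutator length \\ in a simple group of type $F_\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}
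\maketitle

\begin{abstract}
We construct a simple group of type $F_\infty$ in which the values of stable commutator length are exactly the non-negative right-computable real numbers. No finitely presented group can take any other finite value. We also realize the same set of values in the fundamental group of a finite aspherical $2$-complex.
\end{abstract}

\section{Introduction}

Let $G$ be a group. For $g$ in the commutator subgroup $G'$, write $\cl(g)$ for the least number of commutators whose product is $g$. The \emph{stable commutator length} of $g$ is $\scl_G(g) := \lim_n \cl(g^n)/n$. It extends by homogeneity to the elements that have a non-zero power in $G'$, and is infinite on all others. We write $\scl(G)$ for the set of its finite values, and call this set the \emph{spectrum} of $G$. The standard reference is \cite{calegari}. \\

A real number is \emph{right-computable} if it is the limit of a computable non-increasing sequence of rationals. Let $\RC$ be the set of non-negative right-computable numbers. It contains every non-negative real algebraic number, as well as some numbers that are not computable. Heuer \cite{heuer} proved that $\scl(G) \subseteq \RC$ for every recursively presented group $G$, and that each element of $\RC$ occurs in some such group. His examples are infinitely presented, so they do not settle the following problem.

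\begin{question}[Calegari {\cite[Question 5.48]{calegari}}]
\label{q}
Which real numbers are values of $\scl$ in finitely presented groups?
\end{question}

Free groups have rational spectrum \cite{free}. Zhuang \cite{zhuang} found transcendental values in finitely presented groups, and Fournier-Facio and Lodha \cite{FFL} found a group of type $F_\infty$ whose spectrum contains the non-negative elements of $\frac12 \Z[\frac{\sqrt5 - 1}{2}]$. They asked whether all algebraic integers can be reached. In both of these constructions the group is a central extension of a group acting on the circle, and $\scl$ is read off from rotation numbers.

Less is known for simple groups. Caprace and Fujiwara \cite{CF} gave finitely presented simple groups on which $\scl$ does not vanish, and Hyde and Lodha \cite{HL} gave examples of type $F_\infty$. We are not aware of an earlier example of a finitely presented simple group with an irrational value. Our main result is that one simple group of type $F_\infty$ attains every value that Heuer's restriction allows.

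\begin{theorem}
\label{thm:main}
There is a simple group $S$ of type $F_\infty$ with $\scl(S) = \RC$.
\end{theorem}

The group $S$ has torsion. If simplicity is dropped, the finiteness property can be made as strong as possible.

\begin{theorem}
\label{thm:two}
There is a finite aspherical $2$-complex whose fundamental group $G$ has solvable word problem and satisfies $\scl(G) = \RC$.
\end{theorem}

The dimension cannot be lowered, by rationality in free groups. Either theorem answers Question \ref{q} and the question of \cite{FFL}. To obtain Theorem \ref{thm:main}, we build an acyclic variant of the group in Theorem \ref{thm:two} and apply the following embedding theorem.

\begin{theorem}
\label{thm:embed}
Every acyclic group $G$ of type $F_\infty$ with solvable word problem embeds in a simple group $S$ of type $F_\infty$ such that $\scl_S(g) = \scl_G(g)$ for all $g \in G$.
\end{theorem}

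The group in Theorem \ref{thm:two} is a multiple HNN extension of a product of two free groups. Its relations force every homogeneous quasimorphism to define a bounded harmonic function for a probabilistic machine, and $\scl$ then measures the probability that the machine never halts. The lower bound uses counting quasimorphisms on a tree, in the tradition of Brooks and Rolli \cite{rolli}.

The group in Theorem \ref{thm:embed} is the topological full group of a measure-preserving action on a Cantor set. It is related to the twisted Brin--Thompson groups of Belk and Zaremsky \cite{BZ} and to the groups of reversible Turing machines of \cite{BKS}. The invariant measure preserves $\scl$, by an averaging argument like that of Gambaudo and Ghys \cite{GG}. It also rules out the compressions on which the usual finiteness proofs for Thompson-like groups depend. For finite presentation we combine a finitely presented central extension with control of the Schur multiplier. This strategy is familiar from Steinberg groups \cite{KM}, and it is used for a measure-preserving full group in \cite{OAIamen}. For type $F_\infty$ we show that the obstruction in each higher degree is a trivial module, and then use Li's homology computations \cite{li}.

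Theorems \ref{thm:main} and \ref{thm:embed} use the recent solution of the $F_\infty$ Boone--Higman problem \cite{OAI}, in the form of Theorem \ref{thm:OAI} below. Theorem \ref{thm:two} does not depend on it.

\section{Preliminaries}

Groups act on the left, and homology has integer coefficients unless others are shown. A group is \emph{acyclic} if it has the homology of a point.

\subsection{Stable commutator length}

A function $\phi : G \to \R$ is a \emph{quasimorphism} if its \emph{defect} $D(\phi) := \sup_{g,h} |\phi(g) + \phi(h) - \phi(gh)|$ is finite. It is \emph{homogeneous} if it is a homomorphism on each cyclic subgroup. Homogeneous quasimorphisms are invariant under conjugation and additive on commuting elements.

The \emph{homogenization} $\bar\phi(g) := \lim_n \phi(g^n)/n$ is a homogeneous quasimorphism at bounded distance from $\phi$. The coboundary of $\phi$ defines a class in the bounded cohomology $H^2_b(G;\R)$, and $D(\bar\phi) \leq 2 \|[\delta \phi]\| \leq 2D(\phi)$ \cite[Lemma 2.58]{calegari}.

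\begin{theorem}[Bavard \cite{bavard}; see {\cite[Lemma 2.69, Theorem 2.70]{calegari}}]
\label{thm:bavard}
For $g \in G'$,
$$\scl(g) = \sup_\phi \frac{|\phi(g)|}{2D(\phi)} = \frac14 \lim_{n \to \infty} \frac{\|g^n\|_B}{n}.$$
Here $\phi$ ranges over homogeneous quasimorphisms of positive defect, and $\|g\|_B$ is the infimum of the $\ell^1$-norms of real $2$-chains in the bar complex with boundary $g$.
\end{theorem}

\begin{theorem}[\cite{BBFIPP}]
\label{thm:amenable}
Let $G$ be the fundamental group of a finite graph of countable groups with amenable edge groups. Every real bounded cohomology class of positive degree on a vertex group is the restriction of a class on $G$ with the same norm.
\end{theorem}

\subsection{Finiteness properties}

A group has \emph{type $F_n$} if it has a classifying space with finite $n$-skeleton, \emph{type $F_\infty$} if this holds for all $n$, and \emph{type $F$} if it has a finite classifying space. Type $F_n$ is a commensurability invariant, and it is preserved by extensions and by ascending HNN extensions.

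Let $k \geq 2$, and let $H$ have a classifying space with finite $k$-skeleton. Then $H$ has type $F_{k+1}$ if and only if the cellular $k$-cycles of the universal cover form a finitely generated $\Z H$-module. For all of this see \cite{geoghegan}.

\begin{proposition}[Brown \cite{brown}]
\label{prop:brown}
Let $H$ act on an $(n-1)$-connected complex with finitely many orbits of cells of dimension at most $n$. If these cells have stabilizers of type $F_n$, then $H$ has type $F_n$.
\end{proposition}

For a group $P$ acting on a set $I$, let $P_F$ denote the pointwise stabilizer of a subset $F$. The action is \emph{oligomorphic} if there are finitely many orbits on $I^m$ for every $m$. The next lemma is a special case of \cite{BCK}.

\begin{lemma}
\label{lem:wreath}
If $P$ acts oligomorphically on $I$, and $P_F$ has type $F_n$ for every finite $F \subseteq I$, then $(\bigoplus_I \Z/2) \rtimes P$ has type $F_n$.
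\end{lemma}

\begin{proof}
Apply Proposition \ref{prop:brown} to the infinite cube with vertex set $\bigoplus_I \Z/2$. A face spanned by the directions in $F$ has stabilizer virtually isomorphic to $P_F$.
\end{proof}

A \emph{complex of simplices} is a regular CW complex in which each closed cell, with its faces, is a simplex. Distinct cells may have the same vertices.

\begin{lemma}
\label{lem:cone}
For every $k$ there is a number $N_k$ with the following property. Let $\Delta$ be a complex of simplices in which every subcomplex with $m \leq N_k$ cells lies in a contractible subcomplex with at most $2m+1$ cells. Then $\Delta$ is $k$-connected.
\end{lemma}

\begin{proof}
Fix a vertex $v$. By induction on $j \leq k$, assign to each $j$-cell $\sigma$ a contractible subcomplex containing $v$, $\sigma$ and the subcomplexes assigned to the proper faces of $\sigma$. Its size can be bounded in terms of $j$ alone, and these bounds determine $N_k$. The assignment carries both the inclusion of the $k$-skeleton and the constant map to $v$, so these maps are homotopic.
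\end{proof}

\subsection{Groups acting on Cantor sets}

\begin{definition}
An action of a group $P$ on a countably infinite set $I$ is \emph{admissible} if it is faithful and oligomorphic, and $P_F$ has type $F_\infty$ for every finite $F \subseteq I$, including $F = \emptyset$.
\end{definition}

\begin{theorem}[OpenAI {\cite[Sections 1.1 and 4]{OAI}}]
\label{thm:OAI}
Every finitely generated group with solvable word problem embeds in a group that has an admissible action.
\end{theorem}

Let $\Sigma$ act faithfully on a countable set $J$, and let $\mathfrak C = \{0,1\}^{\N}$. A \emph{twist map} between clopen subsets of $\mathfrak C^J$ is a homeomorphism that locally permutes the coordinates by some $\sigma \in \Sigma$ and replaces finite prefixes in finitely many coordinates. The germ at a point determines $\sigma$. Any two non-empty clopen sets are related by a twist map.

The \emph{twisted Brin--Thompson group} $\mathcal V(\Sigma)$ consists of the twist maps $\mathfrak C^J \to \mathfrak C^J$. Its subgroup supported on any non-empty clopen set is again isomorphic to $\mathcal V(\Sigma)$.

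\begin{theorem}[Belk--Zaremsky {\cite[Theorem D]{BZ}}, Palmer--Wu {\cite[Theorem C]{PW}}]
\label{thm:twisted}
If the action of $\Sigma$ on $J$ is admissible, then $\mathcal V(\Sigma)$ has type $F_\infty$ and is acyclic.
\end{theorem}

An ample groupoid has \emph{comparison} if the following holds for non-empty compact open sets $U, V$ of units: if every non-zero invariant measure is smaller on $U$ than on $V$, then a compact open bisection carries $U$ into $V$. The next statement combines Theorems A and B of \cite{li} with the Morita invariance proved there.

\begin{theorem}[Li \cite{li}]
\label{thm:li}
Let $\mathcal G$ be a minimal ample groupoid with comparison whose unit space is a Cantor set. There is a connective spectrum $\mathbb K$ with homology $H_*(\mathcal G)$ such that, for every non-empty clopen $U$, the topological full group of $\mathcal G|_U$ has the homology of $\Omega_0^\infty \mathbb K$.
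\end{theorem}

\section{The two-dimensional group}

We treat two cases at once. In the \emph{free case}, $A$ is the free group of rank two. In the \emph{acyclic case}, $A$ has a $C'(1/6)$ presentation $\langle a, b \mid au, bv \rangle$, where $u, v$ are long words in the commutator subgroup of the free group. The presentation complex is then aspherical and acyclic.

In both cases $A$ is a torsion-free non-elementary hyperbolic group of type $F$. So it contains free groups of every finite rank, its word problem is solvable, and membership in a cyclic subgroup is decidable.

\begin{proposition}
\label{prop:G}
In each case there is a group $G$ of type $F$ with solvable word problem and $\scl(G) = \RC$. In the free case $G$ has a finite $2$-dimensional classifying space. In the acyclic case $G$ is acyclic.
\end{proposition}

The free case is Theorem \ref{thm:two}.

\subsection{The construction}

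Let $q_{e,n}$ be the minimum of $1$ and the non-negative rationals printed by the $e$-th Turing machine in its first $n$ steps. The numbers $\alpha_e := \lim_n q_{e,n}$ exhaust $\RC \cap [0,1]$.

Let $\Xi$ be the free group on $\xi_0, \xi_1$. Let $\mathcal U_e \subset \Xi$ consist of the positive words $\xi_{j_n} \cdots \xi_{j_1}$, $n \geq 0$, with $\sum_i j_i 2^{-i} \geq q_{e,n}$. These sets are decidable, uniformly in $e$, and closed under left multiplication by $\xi_0$ and $\xi_1$. The proportion of positive words of length $n$ that lie outside $\mathcal U_e$ is
\begin{equation}
\label{eq:prop}
p_{e,n} := 2^{-n} \lceil 2^n q_{e,n} \rceil, \qquad \text{so} \qquad \lim_n p_{e,n} = \alpha_e.
\end{equation}

On $\Omega := \N \times \Xi \times \{\pm 1\}$ define three computable permutations:
$$x_j(e,u,\epsilon) = (e, \xi_j u, \epsilon) \quad (j = 0,1), \qquad
x_*(e,u,\epsilon) = \begin{cases} (e,u,-\epsilon) & u \in \mathcal U_e, \\ (e,u,\epsilon) & u \notin \mathcal U_e. \end{cases}$$
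The semidirect product of $\bigoplus_\Omega \Z/2$ with the free group on $x_0, x_1, x_*$ has a recursive presentation on countably many generators. By Higman's theorem \cite{higman} it embeds in a finitely presented group $H$. Thus $H$ contains distinct commuting involutions $\ell_\omega$, $\omega \in \Omega$, with $x \ell_\omega x^{-1} = \ell_{x\omega}$ for $x \in \{x_0,x_1,x_*\}$. \\

Take five copies of $A$, and put
$$Q := A_0 * A_0', \qquad K := Q * A_1 * A_2 * A_3.$$
Choose a finitely generated free subgroup $E_0 \leq A_0$ with an epimorphism onto $H$, and a non-trivial $s \in A_0'$. This gives a free group $E := E_0 * \langle s \rangle \leq Q$ and an epimorphism $\pi : E \to H * \langle s \rangle$. Since the target is finitely presented, Mihailova's fibre product
$$M := \{(u,v) \in E \times E \mid \pi(u) = \pi(v)\}$$
is finitely generated \cite{mihailova}.

Let $M$ act on $Q$ by $(u,v) \cdot g = ugv^{-1}$. Its orbits in $E$ are the preimages of the conjugacy classes of $H * \langle s \rangle$. Let $\mathcal C_\omega$ be the preimage of the class of $\ell_\omega s$. The sets $\mathcal C_\omega$ are pairwise disjoint, by the conjugacy criterion in free products.

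We use two kinds of automorphism of $K$.
\begin{enumerate}
\item For $j \in \{0,1,*\}$, choose a lift $\tilde x_j \in E_0$ of $x_j$. Let $\sigma_j$ send $a \in A_0'$ to $\tilde x_j^{-1} a \tilde x_j$ and fix the other four factors. It preserves $Q$ and $E$, and induces the automorphism $s \mapsto x_j^{-1} s x_j$ of $H * \langle s \rangle$. Hence $\sigma_j(\mathcal C_\omega) = \mathcal C_{x_j \omega}$.
\item For $m = (u,v) \in M$, let $\theta_m$ fix $Q$, send $a \in A_1$ to $u^{-1} a u$, and send $b \in A_2 * A_3$ to $v^{-1} b v$.
\end{enumerate}
Fix non-trivial elements $a_i \in A_i$ for $i = 1,2,3$, and set
$$w_g := a_1 \, g \, a_2 a_3 \, g^{-1} \qquad (g \in Q).$$
Then $\sigma_j(w_g) = w_{\sigma_j(g)}$, and $\theta_m(w_g)$ is conjugate to $w_{m \cdot g}$. Let $\mathcal R$ consist of $\sigma_*$ and the $\theta_m$ for $m$ in a finite generating set of $M$.

\begin{definition}
Let $G_0$ be the multiple HNN extension of $K \times K$ with stable letters $t$, $t'$ and $t_\rho$ ($\rho \in \mathcal R$), and relations, for all $k \in K$,
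$$t (k,k) t^{-1} = (\sigma_0 k, \sigma_1 k), \qquad t' (k,1) t'^{-1} = (1,k), \qquad t_\rho (k,k) t_\rho^{-1} = (\rho k, \rho k).$$
In the free case put $G := G_0$. In the acyclic case, form $G$ by amalgamating one new copy of $A$ to $G_0$ for each stable letter, identifying that letter with a non-trivial element of the copy.
\end{definition}

All vertex and edge groups have type $F$, so $G$ has type $F$. In the free case the associated graph of spaces consists of a product of two roses and finitely many products of a rose with an interval. It is a finite aspherical $2$-complex. In the acyclic case $K$ and $K \times K$ are acyclic, so $G_0$ has the homology of the free group on its stable letters. The Mayer--Vietoris sequence then shows that $G$ is acyclic.

Each associated subgroup of $K \times K$ is a factor or the graph of an automorphism of $K$, so it has decidable membership. By Britton's lemma, $G_0$ has solvable word problem. To decide whether an element of $G_0$ is a power of a given stable letter, compare it with the power given by its exponent sum. Hence $G$ has solvable word problem too. \\

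Choose $g_e^\pm \in \mathcal C_{(e,1,\pm1)}$, and put
$$h_e := \big(w_{g_e^+},\, w_{g_e^-}^{-1}\big) \in K \times K.$$
We will show that $\scl_G(h_e) = \alpha_e/4$.

\subsection{The upper bound}

\begin{lemma}
\label{lem:upper}
Every homogeneous quasimorphism $\Phi$ on $G$ satisfies $|\Phi(h_e)| \leq \frac12 \alpha_e D(\Phi)$.
\end{lemma}

\begin{proof}
Put $\phi(k) := \Phi(k,k)$ and $D := D(\Phi)$, so that $D(\phi) \leq D$. The relations of $G_0$ give
$$\Phi(k,k') = \tfrac12\big(\phi(k) + \phi(k')\big), \qquad \phi = \tfrac12(\phi \circ \sigma_0 + \phi \circ \sigma_1), \qquad \phi \circ \rho = \phi \quad (\rho \in \mathcal R).$$
The function $\nu(g) := \phi(w_g)$ on $Q$ is therefore $M$-invariant. It takes a single value $\nu(\omega)$ on $\mathcal C_\omega$, and
$$\nu(\omega) = \nu(x_* \omega) = \tfrac12 \big(\nu(x_0 \omega) + \nu(x_1 \omega)\big).$$
So the function $\delta(u) := \nu(e,u,1) - \nu(e,u,-1)$ vanishes on $\mathcal U_e$ and satisfies $\delta(u) = \frac12(\delta(\xi_0 u) + \delta(\xi_1 u))$.

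We claim that $|\delta(u)| \leq D$ for all $u$. Write $\omega_\pm = (e,u,\pm1)$. Choose $c, g_+, g_- \in E$ with $\pi(c) = \ell_{\omega_+} \ell_{\omega_-}$ and $\pi(g_\pm) = \ell_{\omega_\pm} s$. Then $c g_\pm \in \mathcal C_{\omega_\mp}$. With $\kappa := a_1 c^{-1} a_1^{-1} c$, we have $w_g = \kappa \cdot c^{-1} w_{cg} c$ for every $g \in Q$. Thus
$$|\nu(g) - \nu(cg) - \phi(\kappa)| \leq D.$$
Taking $g = g_\pm$ gives $|{\pm \delta(u)} - \phi(\kappa)| \leq D$ for both signs, which proves the claim.

Now $\delta(1)$ is the average of $\delta$ over the positive words of length $n$, so $|\delta(1)| \leq p_{e,n} D$. Since $\Phi(h_e) = \delta(1)/2$, the lemma follows from \eqref{eq:prop}.
\end{proof}

\subsection{The lower bound}

Let $\mathcal T$ be the Bass--Serre tree of $K = Q * A_1 * A_2 * A_3$ in which, for $k \in K$ and $i = 1,2,3$, an edge $(k,i)$ joins $kQ$ to $kA_i$. We call $i$ the \emph{type} of this edge. Let $\mathcal L$ be the set of vertices of the form $kA_i$. A \emph{turn} is an ordered pair of distinct edges at a vertex $kQ$.

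Given $\lambda : Q \to [-1,1]$, assign the weight $\lambda(g)/2$ to the turns
$$\big((k,1),(kg,2)\big) \quad \text{and} \quad \big((kg,3),(k,1)\big) \qquad (k \in K,\ g \in Q).$$
Give the reversed turns the opposite weights, and all other turns weight $0$. For $p,p' \in \mathcal L$, let $f_\lambda(p,p')$ be the total weight of the turns along the geodesic from $p$ to $p'$. This function is $K$-invariant and antisymmetric. Moreover
\begin{equation}
\label{eq:tripod}
|f_\lambda(p,p') + f_\lambda(p',p'') + f_\lambda(p'',p)| \leq 1.
\end{equation}
Indeed, all weights cancel except those of the three turns at the median, which are present only if the median is a coset of $Q$. A turn of non-zero weight has exactly one edge of type $1$, and at most two of these three turns have that property.

Let $p_0$ be the vertex $A_1$. The path
$$A_1,\quad a_1 Q,\quad a_1 g A_2,\quad a_1 g a_2 Q,\quad a_1 g a_2 A_3,\quad w_g Q,\quad w_g A_1$$
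is a fundamental segment of the axis of $w_g$. Its three turns have weights $\lambda(g)/2$, $0$ and $\lambda(g)/2$. Hence
\begin{equation}
\label{eq:axis}
f_\lambda(p_0, w_g^n p_0) = n \lambda(g) \qquad (n \in \Z).
\end{equation}

The automorphisms $\sigma_j$ and $\theta_m$, with $m = (u,v)$, act on $\mathcal T$ by
$$\hat\sigma_j(k,i) = (\sigma_j k, i), \qquad \hat\theta_m(k,1) = (\theta_m(k) u^{-1}, 1), \qquad \hat\theta_m(k,i) = (\theta_m(k) v^{-1}, i) \quad (i = 2,3).$$
For each such automorphism $\rho$ we have $\hat\rho k \hat\rho^{-1} = \rho(k)$ on $\mathcal T$. The formulas also show that
\begin{equation}
\label{eq:natural}
f_\lambda(\hat\sigma_j p, \hat\sigma_j p') = f_{\lambda \circ \sigma_j}(p,p'), \qquad f_\lambda(\hat\theta_m p, \hat\theta_m p') = f_{\lambda \circ m}(p,p').
\end{equation}

\begin{lemma}
\label{lem:lower}
There is a homogeneous quasimorphism on $G$ of defect at most $2$ whose value on $h_e$ is $\alpha_e$ for every $e$.
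\end{lemma}

\begin{proof}
Give $X := \{0,1\}^\Z$ the uniform product measure, and let $(Tz)_n := z_{n-1}$. For $z \in X$ define $\lambda_z : Q \to \{0,\pm1\}$ as follows. It equals $\epsilon$ on $\mathcal C_{(e,u,\epsilon)}$ if none of
$$u,\quad \xi_{z_1} u,\quad \xi_{z_2} \xi_{z_1} u,\quad \dots$$
lies in $\mathcal U_e$, and it vanishes everywhere else. This function does not depend on $z_0$, and it is invariant under $M$ and $\sigma_*$. Since $\mathcal U_e$ is closed under left multiplication by $\xi_0$ and $\xi_1$, we also have $\lambda_{Tz} = \lambda_z \circ \sigma_{z_0}$.

Let $z'$ denote $z$ with the coordinate $z_0$ changed. The formulas
\begin{align*}
(k_0,k_1)(z,p) &= (z, k_{z_0} p), & t(Tz,p) &= (z, \hat\sigma_{z_0} p), \\
t'(z,p) &= (z',p), & t_\rho(z,p) &= (z, \hat\rho p)
\end{align*}
respect the relations of $G_0$, so they define an action on $X \times \mathcal L$. This action covers a measure-preserving action on $X$. By \eqref{eq:natural}, it preserves the family of functions $f_{\lambda_z}$ on the fibres. Therefore $G_0$ acts on the locally constant sections $X \to \mathcal L$ and preserves the pairing
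$$f(\mathbf p, \mathbf p') := \int_X f_{\lambda_z}\big(\mathbf p(z), \mathbf p'(z)\big) \, dz.$$
Regard $p_0$ as a constant section. By \eqref{eq:tripod}, $\psi(g) := f(p_0, g p_0)$ is a quasimorphism on $G_0$ of defect at most $1$.

By \eqref{eq:prop} we have $\int \lambda_z(g_e^\pm) \, dz = \pm \alpha_e$. Using \eqref{eq:axis} and the independence of $\lambda_z$ from $z_0$, we get
$$\psi(h_e^n) = \frac n2 \int_X \lambda_z(g_e^+) \, dz - \frac n2 \int_X \lambda_z(g_e^-) \, dz = n \alpha_e.$$
In the free case, $\bar\psi$ is the required quasimorphism.

In the acyclic case, Theorem \ref{thm:amenable} extends $[\delta\psi]$ to a class on $G$ of norm at most $1$. Since $H^2(G;\R) = 0$, this class equals $[\delta \Psi]$ for a homogeneous quasimorphism $\Psi$, and $D(\Psi) \leq 2$. On $G_0$ the difference $\Psi - \bar\psi$ is a homomorphism. It vanishes on $h_e$ because $K \times K$ is perfect.
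\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:G}]
By Lemma \ref{lem:upper}, every homomorphism $G \to \R$ vanishes on $h_e$, so some positive power of $h_e$ lies in $G'$. Theorem \ref{thm:bavard} and the last two lemmas give $\scl_G(h_e) = \alpha_e/4$. Every element of $\RC$ is an integer multiple of some $\alpha_e$, so it is the $\scl$ of a power of $h_e$. The reverse inclusion $\scl(G) \subseteq \RC$ is part of Heuer's theorem \cite{heuer}.
\end{proof}

\section{The simple group}

In this section $G$ is any acyclic group of type $F_\infty$ with solvable word problem. We first make $G$ a retract of a suitable permutation group. The idea of prescribing germs at infinity is close to the germ extensions of \cite{BHM}.

\begin{proposition}
\label{prop:P}
There is an acyclic group $P$ that retracts onto $G$ and has an admissible action on a set $I$, in which every non-trivial element has infinite support.
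\end{proposition}

\begin{proof}
By Theorem \ref{thm:OAI}, $G$ lies in a group $\Sigma$ with an admissible action on a set $J$. Put $C := \mathfrak C^J$. Let $P_0$ be the group of homeomorphisms of $\N \times C$ that are locally twist maps between copies of $C$, and that have the form $(n,x) \mapsto (n+l,x)$ for some $l \in \Z$ and all large $n$.

The subgroup $N_m$ supported on $\{0,\dots,m\} \times C$ is isomorphic to $\mathcal V(\Sigma)$. Choose an element of $P_0$ that maps $\{0\} \times C$ onto $\{0,1\} \times C$ and shifts the other copies by one. It conjugates $N_m$ onto $N_{m+1}$. So $P_0$ is an ascending HNN extension of $N_0$, and has type $F_\infty$ by Theorem \ref{thm:twisted}.

Let $I_0$ be the set of non-empty compact open subsets of $\N \times C$. A tuple in $I_0$ cuts the space into Boolean atoms, exactly one of which is non-compact. The $P_0$-orbit of the tuple is determined by which atoms are non-empty. Its stabilizer is a direct product, with one copy of $\mathcal V(\Sigma)$ for each non-empty compact atom and one copy of $P_0$ for the non-compact atom. Hence the action of $P_0$ on $I_0$ is admissible.

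The diagonal action $g(n,x) = (n,gx)$ of $G$ normalizes $P_0$, and no non-trivial element of $G$ acts as an element of $P_0$. So $P_0 \rtimes G$ acts faithfully on $I_0$. Inside $\mathcal V(P_0 \rtimes G)$, the group $G$ then normalizes $N := \mathcal V(P_0)$. It meets $N$ trivially, because a germ determines its permutation of coordinates. Put $P := N \rtimes G$. Both $N$ and $G$ are acyclic, so $P$ is acyclic.

Let $I$ be the set of proper non-empty clopen subsets of $\mathfrak C^{I_0}$. The $N$-orbit of a tuple in $I$ is again determined by which atoms are non-empty, so it is also a $P$-orbit. It follows that each $P_F$, for $F$ finite, maps onto $G$ with kernel a finite direct power of $N$. So $P_F$ has type $F_\infty$. Finally, a non-trivial homeomorphism of a Cantor set moves infinitely many clopen sets.
\end{proof}

Fix such an action. Give $Y := \{0,1\}^I$ the uniform product measure $\mu$. The group
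$$\Gamma := \Big(\bigoplus_I \Z/2\Big) \rtimes P$$
acts on $Y$, with $P$ permuting the coordinates. We call the elements of $\bigoplus_I \Z/2$ \emph{flips}; they act by addition. A \emph{cylinder over} a finite set $F \subset I$ is the set of points with prescribed coordinates on $F$, and its \emph{depth} is $|F|$.

\begin{definition}
A \emph{$\Gamma$-map} is an injection from a clopen subset of $Y$ into $Y$ that agrees near each point with an element of $\Gamma$. For a non-empty clopen set $U$, let $S(U)$ be the group of $\Gamma$-maps from $U$ onto itself. Put $S := S(Y)$. We regard $S(U)$ as a subgroup of $S$, extending its elements by the identity.
\end{definition}

\subsection{Dynamical properties}

We will use the following facts repeatedly.
\begin{enumerate}[(a)]
\item \emph{No non-trivial element of $\Gamma$ is the identity on a cylinder.} This is clear for flips. Suppose the element has image $p \neq 1$ in $P$. Choose $i \neq pi$, both outside the finitely many coordinates involved in the cylinder and in the flip. Then any point of the cylinder with $y_i \neq y_{pi}$ is moved.
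\item \emph{$\Gamma$-maps preserve $\mu$, and any two clopen sets of equal measure are related by a $\Gamma$-map.} Indeed, two such sets are unions of equally many cylinders over one finite set, and flips permute these cylinders transitively. In particular, every $\Gamma$-map between clopen subsets of $U$ extends to an element of $S(U)$.
\item \emph{The stabilizer in $\Gamma$ of a finite chain of nested cylinders has type $F_\infty$.} If the smallest cylinder is over $F$, the stabilizer contains $(\bigoplus_{I \setminus F} \Z/2) \rtimes P_F$ with finite index. So Lemma \ref{lem:wreath} applies.
\end{enumerate}

\begin{lemma}
\label{lem:homology}
Each $S(U)$ is perfect, and $H_j(S(U))$ is finite for all $j \geq 1$.
\end{lemma}

\begin{proof}
The transformation groupoid $\mathcal G$ of the action of $\Gamma$ on $Y$ is minimal. It has comparison by (b), and by (a) the full group of $\mathcal G|_U$ is $S(U)$. Its homology is $H_*(\Gamma; C(Y,\Z))$.

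For finite $F$, the module $C(\{0,1\}^F, \Z)$ is free of rank one over the group ring of $(\Z/2)^F$. Passing to the limit, the homology of the group of flips with coefficients in $C(Y,\Z)$ is concentrated in degree $0$. There, integration against $\mu$ identifies it with the trivial $P$-module $\Z[\frac12]$. Since $P$ is acyclic, $H_*(\mathcal G)$ is $\Z[\frac12]$, concentrated in degree $0$.

The spectrum $\mathbb K$ of Theorem \ref{thm:li} is therefore the sphere spectrum with $2$ inverted. The positive stable stems are finite and the first is $\Z/2$. So $\Omega_0^\infty \mathbb K$ is simply connected with finite homotopy groups, and its homology is as claimed.
\end{proof}

\begin{lemma}
\label{lem:fragment}
Let $\mathcal W$ be a family of clopen subsets of $U$ such that any two points of $U$ lie in a common member. Then the subgroups $S(V)$, $V \in \mathcal W$, generate $S(U)$.
\end{lemma}

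\begin{proof}
By compactness of $U \times U$, we can partition $U$ into cylinders so that the union of any two lies in a member of $\mathcal W$. A \emph{swap} is an involution in $S(U)$ that exchanges two disjoint clopen sets and fixes everything else. Every swap is a product of swaps supported on two of our cylinders, so it lies in the subgroup in question.

Fix one cylinder $Z$ of the partition. Cut $U \setminus Z$ into clopen sets $W_1, \dots, W_m$, each of measure at most $\mu(Z)/2$. Suppose that $s \in S(U)$ is the identity on $W_1 \cup \dots \cup W_{i-1}$. Choose a clopen $W' \subseteq Z \setminus sW_i$ with $\mu(W') = \mu(W_i)$. After composing $s$ with a swap of $sW_i$ and $W'$, and then with a suitable swap of $W'$ and $W_i$, it is the identity on $W_1 \cup \dots \cup W_i$. After $m$ steps we reach an element of $S(Z)$.
\end{proof}

\begin{proposition}
\label{prop:simple}
Each $S(U)$ is simple.
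\end{proposition}

\begin{proof}
Let $N$ be a normal subgroup containing $g \neq 1$. Choose a non-empty clopen $V \subset U$ with $gV \cap V = \emptyset$. For $a,b \in S(V)$, the element $g a^{-1} g^{-1}$ commutes with $a$ and $b$, so
$$[a,b] = [a g a^{-1} g^{-1}, b] \in N.$$
As $S(V)$ is perfect, it lies in $N$. By (b), so does $S(V')$ for every $V' \subseteq U$ with $\mu(V') = \mu(V)$. Lemma \ref{lem:fragment} now gives $N = S(U)$.
\end{proof}

\subsection{Finite presentation}

The goal of this subsection is the following.

\begin{proposition}
\label{prop:fp}
Each $S(U)$ is finitely presented.
\end{proposition}

Write $U$ as a union of $n+2$ cylinders over one finite set $F$. By enlarging $F$ we may assume that $n \geq \max\{8, 2N_1\}$, with $N_1$ as in Lemma \ref{lem:cone}. Using flips on $F$, identify
$$U = \{1,\dots,n,a,b\} \times Y', \qquad \text{where } Y' := \{0,1\}^{I'} \text{ and } I' := I \setminus F.$$
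We call these copies of $Y'$ \emph{sheets}.

Let $\FSym(I)$ be the group of finitely supported permutations of $I$. Its elements act on $Y$ locally by flips. Put
$$\tilde P := \FSym(I) \rtimes P \leq \operatorname{Sym}(I), \qquad \Lambda := \Big(\bigoplus_{I'} \Z/2\Big) \rtimes \tilde P_F.$$
The group $\Lambda$ acts on $Y'$. Each $\gamma \in \Lambda$, acting on the sheet $j$ alone, defines an element of $S(U)$. Conversely, every element of $P$ can be corrected by a finitely supported permutation so that it fixes $F$ pointwise. Hence every element of $S(U)$ is locally of the form $(j,y) \mapsto (j', \gamma y)$ with $\gamma \in \Lambda$.

\begin{lemma}
\label{lem:Lambda}
For every finite $F' \subset I$, the group $\tilde P_{F'}$ is finitely presented. So is $\Lambda$.
\end{lemma}

\begin{proof}
Take the Cayley graph of $\FSym(I)$ with respect to all transpositions, and fill in its $4$-cycles. The result is simply connected, because the relations $\tau^2 = 1$ and $\tau \tau' \tau = \tau''$ among transpositions present $\FSym(I)$. The group $\tilde P$ acts on it with finitely many orbits of cells. Each cell stabilizer is commensurable with a conjugate of some $P_{F''}$, with $F''$ finite.

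Such a stabilizer has finitely many orbits on $\tilde P/\tilde P_{F'} \subseteq I^{|F'|}$, with point stabilizers of type $F_\infty$. Hence $\tilde P_{F'}$ also has finitely many orbits of cells, with stabilizers of type $F_\infty$. Now apply Proposition \ref{prop:brown}, and then Lemma \ref{lem:wreath}.
\end{proof}

Let $L$ be the universal central extension of the alternating group on the $n+2$ sheets. It is a double cover, with $H_1(L) = H_2(L) = 0$. Write $C(W,L)$ for the group of locally constant functions $Y' \to L$ supported on a clopen set $W$. For finite $E \subset I'$, let $L_E \cong L^{2^{|E|}}$ consist of the functions that depend only on the coordinates in $E$. Since $L$ is perfect, each non-empty $E$ has $L_E$ generated by the subgroups $L_{\{i\}}$, $i \in E$.

\begin{lemma}
\label{lem:colimit}
The group $C(Y',L) \rtimes \Lambda$ is finitely presented.
\end{lemma}

\begin{proof}
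For finite $E \subset I'$, let $\hat L_E$ be the colimit of the groups $L_{E'}$ with $E' \subseteq E$ and $|E'| \leq 3$. We prove by induction on $|E|$ that the surjection $\hat L_E \to L_E$ is an isomorphism. This is clear for $|E| \leq 3$.

Suppose that $|E| \geq 4$, and fix $i \in E$. For $\epsilon = 0,1$, let $M_\epsilon \leq \hat L_E$ be generated by those elements of the groups $L_{\{i,j\}}$, $j \in E \setminus \{i\}$, that are supported on $\{y_i = \epsilon\}$. The subgroups $M_0$ and $M_1$ generate $\hat L_E$. They commute, since this can be checked in the groups $L_{\{i,j,j'\}}$. So both are normal, and $M_0 \cap M_1$ is central.

Substituting $y_i = \epsilon$ defines a retraction $r_\epsilon : \hat L_E \to \hat L_{E \setminus \{i\}} = L_{E \setminus \{i\}}$. Every $x \in L_{\{i,j\}}$ is congruent to $r_\epsilon(x)$ modulo $M_{1-\epsilon}$. These elements generate, so $\ker r_\epsilon \leq M_{1-\epsilon}$. The kernel of $\hat L_E \to L_E$ is $\ker r_0 \cap \ker r_1$, which is therefore central. It is trivial because $\hat L_E$ is perfect and $H_2(L_E) = 0$.

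Thus $C(Y',L)$ is the colimit of the finite groups $L_E$ with $|E| \leq 3$. The finitely presented group $\Lambda$ permutes these with finitely many orbits and finitely generated stabilizers. A finite presentation of the semidirect product is obtained from presentations of $\Lambda$ and of one $L_E$ in each orbit. One adds the action of generators of the stabilizers, and one identification for each orbit of inclusions.
\end{proof}

Take one copy $\Lambda_j = \{\gamma_j \mid \gamma \in \Lambda\}$ of $\Lambda$ for each sheet $j$. Amalgamate $\prod_j \Lambda_j$ with $C(Y',L) \rtimes \Lambda$ along the diagonal copy of $\Lambda$. The amalgam maps to $S(U)$, with $C(Y',L)$ acting by $d(j,y) = (d(y)j, y)$.

For a set $J$ of at least five sheets, let $L^J \leq L$ be the commutator subgroup of the preimage of $\Alt(J)$. It is perfect, and it contains the unique lift of order $3$ of each $3$-cycle in $J$. Let $\hat S$ be the quotient of the amalgam by the following relations, all of which hold in $S(U)$.
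\begin{enumerate}[(R1)]
\item $\Lambda_j$ commutes with $C(Y', L^J)$, where $J$ is the set of sheets other than $j$.
\item For each transposition $\tau = (i \; i')$ of $I'$ and each sheet $j$, the element $\tau_j$ commutes with $C(\{y_i = y_{i'}\}, L)$.
\item $l \gamma_j l^{-1} = \gamma_{l(j)}$ for every constant function $l \in L$.
\end{enumerate}

The group $\hat S$ is finitely presented. For (R1), the diagonal $\Lambda$ normalizes the finitely generated group $\Lambda_j$, and $C(Y',L^J)$ is generated by finitely many orbits under the diagonal. For (R2), all transpositions are conjugate under $\tilde P_F$. For a fixed $\tau$, the group $C(\{y_i = y_{i'}\}, L)$ is generated by finitely many orbits under the diagonal copy of $\tilde P_{F \cup \{i,i'\}}$, which centralizes $\tau_j$. For (R3), it suffices to use generators of $\Lambda$.

Let $U_n$ be the union of the first $n$ sheets. Let $\hat S_n \leq \hat S$ be generated by $\Lambda_1, \dots, \Lambda_n$ and $C(Y', L^{\{1,\dots,n\}})$.

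\begin{lemma}
\label{lem:onto}
The maps $\hat S \to S(U)$ and $\hat S_n \to S(U_n)$ are surjective. In particular, $S(V)$ is finitely generated for every non-empty clopen $V$.
\end{lemma}

\begin{proof}
The same argument applies to both maps. By Proposition \ref{prop:simple}, it is enough that the image contain every element of order $3$ that cyclically permutes three disjoint clopen sets and fixes the rest. Such an element is a product of elements of the form
$$(j_1, \gamma^{(1)} y) \mapsto (j_2, \gamma^{(2)} y) \mapsto (j_3, \gamma^{(3)} y) \mapsto (j_1, \gamma^{(1)} y) \qquad (y \in W),$$
with $\gamma^{(r)} \in \Lambda$. If the three sheets are distinct, this is a conjugate under $\prod \Lambda_j$ of a $3$-cycle of sheets over $W$. If two of the sets share a sheet, we can move one of them to an unused sheet. To do so, conjugate by a $3$-cycle of sheets over its projection to $Y'$ that involves two unused sheets. This does not move the other two sets, and at most two such steps make the sheets distinct.
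\end{proof}

\begin{lemma}
\label{lem:central}
The kernel of $\hat S_n \to S(U_n)$ is central in $\hat S$.
\end{lemma}

\begin{proof}
We first show that if $\gamma \in \Lambda$ is the identity on a clopen set $W$, then $\gamma_j$ commutes with $C(W,L)$ in $\hat S$. By compactness it suffices to prove this for some neighbourhood of each $y \in W$. By (a), the image of $\gamma$ in $P$ is trivial, so $\gamma$ involves only a finite set $E$ of coordinates. Conjugating by a diagonal flip, we may assume that $y$ vanishes on $E$. Since $\gamma$ fixes $y$, it is then a product of transpositions of $E$. Now (R2) applies on the cylinder over $E$ that contains $y$.

For $j \leq n$, let $c_j \in L$ be the lift of order $3$ of the cycle $(j \; a \; b)$. Let $c_j(W)$ be the function equal to $c_j$ on $W$ and to $1$ elsewhere. Conjugation by the diagonal element $\gamma$ sends $c_j(W)$ to $c_j(\gamma W)$. By (R1), we therefore have
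$$c_j(\gamma, W) := \gamma_j \, c_j(W) \, \gamma_j^{-1} = (\gamma_a \gamma_b)^{-1} c_j(\gamma W) (\gamma_a \gamma_b).$$

The first expression shows how the groups $\Lambda_i$, $i \leq n$, act. Conjugation by $\delta_i \in \Lambda_i$ sends $c_j(\gamma,W)$ to $c_j(\delta\gamma, W)$ if $i = j$, and fixes it otherwise. The second expression handles $d \in C(Y', L^{\{1,\dots,n\}})$, which commutes with $\gamma_a$ and $\gamma_b$. If $d$ has the constant value $l$ on $\gamma W$, it conjugates $c_j(\gamma,W)$ to $c_{l(j)}(\gamma,W)$.

Let $w \in \hat S_n$, $j \leq n$ and $y \in Y'$. By induction on the length of $w$, there are a clopen neighbourhood $W_0$ of $y$, a sheet $j' \leq n$ and $\gamma \in \Lambda$ such that
$$w(j,x) = (j', \gamma x) \quad \text{for } x \in W_0, \qquad w \, c_j(W) \, w^{-1} = c_{j'}(\gamma, W) \quad \text{for all clopen } W \subseteq W_0.$$
If $w$ acts trivially, then $j' = j$ and $\gamma$ is the identity on $W_0$. By the first paragraph, $w$ commutes with these elements $c_j(W)$. By compactness, it commutes with $c_j(W)$ for all clopen $W \subseteq Y'$ and all $j \leq n$. These elements generate $C(Y',L)$. Finally, $w$ commutes with $\Lambda_a$ by (R1), and $\Lambda_a$ and $C(Y',L)$ generate $\hat S$ by (R3).
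\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fp}]
Consider the simplicial complex whose vertices are the $\Gamma$-maps $U \setminus U_n \to U$, and whose simplices are the sets of maps with pairwise disjoint images. By the choice of $n$, for any $N_1$ vertices there is a vertex whose image avoids all of theirs. So the complex is simply connected, by Lemma \ref{lem:cone}.

By (b), $S(U)$ acts transitively on the ordered simplices of each dimension. One vertex stabilizer is $S(U_n)$, and the edge stabilizers are finitely generated by Lemma \ref{lem:onto}. By Brown's presentation \cite{brown_pres}, $S(U)$ is obtained from $S(U_n)$ by adding finitely many generators and finitely many relations.

Since $\hat S$ is finitely generated, it follows that the kernel of $\hat S \to S(U)$ is normally generated by $\ker(\hat S_n \to S(U_n))$ and finitely many further elements. Kill those elements. By Lemma \ref{lem:central}, the resulting finitely presented group $S^*$ is a central extension of $S(U)$. Its kernel $N$ fits in an exact sequence
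$$H_2(S(U)) \to N \to H_1(S^*).$$
So $N$ is finitely generated by Lemma \ref{lem:homology}, and $S(U) = S^*/N$ is finitely presented.
\end{proof}

\subsection{Higher finiteness properties}

\begin{proposition}
\label{prop:Finf}
Each $S(U)$ has type $F_\infty$.
\end{proposition}

Fix $U$, and an integer $d$ with $2^{-d} < \mu(U)$. A \emph{chart} is a $\Gamma$-map $f : Z \to U$, where $Z$ is a cylinder of depth at least $d$. A \emph{box} is a chart up to precomposition with an element of $\Gamma$. A box $B$ has a well-defined depth and a well-defined image $\bar B \subsetneq U$. We write $B' \leq B$ if $B'$ is obtained by restricting a chart of $B$ to a subcylinder.

Let $\mathcal B_n$ be the order complex of the boxes of depth at most $n$. By (b) and oligomorphy, $S(U)$ acts on it with finitely many orbits of simplices. The stabilizer of a simplex $\sigma$ with largest box $B$ is
\begin{equation}
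\label{eq:stab}
\Gamma_\sigma \times S(U \setminus \bar B),
\end{equation}
where $\Gamma_\sigma$ is the stabilizer in $\Gamma$ of a chain of cylinders. By (c), $\Gamma_\sigma$ has type $F_\infty$. For $y \in U$, let $\mathcal B_n(y)$ be the full subcomplex on the boxes with $y \in \bar B$.

\begin{lemma}
\label{lem:boxes}
For every $k$ there is $n$ such that $\mathcal B_n(y)$ is $k$-connected for all $y \in U$.
\end{lemma}

\begin{proof}
Write $Z_E$ for the cylinder over $E$ that contains $y$. By (a), each box whose image contains $y$ has a unique chart $f : Z_E \to U$ that is the identity near $y$. On these charts the order is restriction. Any two of them agree on some cylinder containing $y$, so the poset is directed and $\bigcup_n \mathcal B_n(y)$ is contractible.

To pass from $\mathcal B_{n-1}(y)$ to $\mathcal B_n(y)$, we cone off, for each such chart $f : Z_E \to U$ with $|E| = n$, the poset $\Delta$ of its proper extensions. It suffices to show that $\Delta$ is $k$-connected whenever
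$$n > N_k + d \qquad \text{and} \qquad 2(N_k + 1) 2^{-n} \leq \mu(U).$$

An element of $\Delta$ is a pair $(J, f')$, where $\emptyset \neq J \subseteq E$, $|J| \leq n - d$, and $f' : Z_{E \setminus J} \to U$ is a chart extending $f$. Its restrictions in $\Delta$ are indexed by the non-empty subsets of $J$. So $\Delta$ is the face poset of a complex of simplices. Let $W_J$ be the cylinder over $E$ whose prescribed coordinates differ from those of $y$ exactly on $J$. Then
$$Z_{E \setminus J} = \bigsqcup_{J' \subseteq J} W_{J'}.$$

Let $\mathcal K$ be a subcomplex with $m \leq N_k$ cells, and let $\mathcal K_+$ be $\mathcal K$ together with the empty cell $(\emptyset, f)$. At most $m$ elements of $E$ occur in the sets $J$ of these cells, so we can choose $i \in E$ that occurs in none. The images of the charts in $\mathcal K_+$ together have measure at most $(m+1) 2^{-n}$.

So for each $\sigma = (J,f') \in \mathcal K_+$ we can choose a $\Gamma$-map $e_\sigma : W_{J \cup \{i\}} \to U$, in such a way that these $m+1$ maps have images disjoint from each other and from the images of the charts in $\mathcal K_+$. Extend $\sigma$ to a cell indexed by $J \cup \{i\}$ by using $e_{\sigma'}$ on $W_{J' \cup \{i\}}$, where $\sigma'$ is the face of $\sigma$ indexed by $J' \subseteq J$. These extensions are compatible with passing to faces. Together with $\mathcal K$ they form a cone with $2m+1$ cells, and Lemma \ref{lem:cone} applies.
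\end{proof}

We prove Proposition \ref{prop:Finf} by induction. Suppose that, for some $k \geq 2$, every $S(V)$ has type $F_k$. For each $V$ fix a classifying space of $S(V)$ with finite $k$-skeleton. Let $C_*(V)$ be the cellular chain complex of its universal cover, and let $\mathcal Z(V) \leq C_k(V)$ be the module of $k$-cycles. For $V \subseteq U$, a \emph{comparison map} $C_*(V) \to C_*(U)$ is an $S(V)$-equivariant chain map that preserves the augmentation.

The next lemma says that, modulo a fixed finitely generated submodule, every cycle is a sum of cycles supported away from any prescribed point.

\begin{lemma}
\label{lem:avoid}
There are a finitely generated submodule $M \leq \mathcal Z(U)$, finitely many non-empty clopen sets $V_i \subsetneq U$, and comparison maps $\iota_i : C_*(U \setminus V_i) \to C_*(U)$, such that for every $y \in U$,
$$\mathcal Z(U) = M + \sum_i \; \sum_{g \in S(U) :\; y \in gV_i} g \, \iota_i \mathcal Z(U \setminus V_i).$$
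\end{lemma}

\begin{proof}
Choose $n$ as in Lemma \ref{lem:boxes}. Let $B_i$ represent the orbits of vertices of $\mathcal B_n$, and put $V_i := \bar B_i$.

The rebuilt Borel construction \cite[Section 6.1]{geoghegan} gives a free $S(U)$-CW complex $T$ with an equivariant map to $\mathcal B_n$. The preimage of each subcomplex is a subcomplex homotopy equivalent to it. The cells over an orbit representative $\sigma$ are the products of $\sigma$ with the cells of a prescribed contractible free complex for the stabilizer of $\sigma$.

For the stabilizer \eqref{eq:stab} we prescribe a product. Its first factor is a complex for $\Gamma_\sigma$ with one orbit of vertices and finitely many orbits of cells in each dimension. Its second factor is the complex already fixed for $S(U \setminus \bar B)$. Then all but finitely many orbits of $(k+1)$-cells of $T$ are represented by \emph{exceptional cells} $\{B_i\} \times \{\mathrm{pt}\} \times e$, where $e$ is a $(k+1)$-cell for $S(U \setminus V_i)$.

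Choose an equivariant, augmentation-preserving chain map $\beta : C_*(T) \to C_*(U)$. Its restriction to the subcomplex $\{B_i\} \times \{\mathrm{pt}\} \times (\text{second factor})$ defines $\iota_i$. Let $T(y)$ be the preimage of $\mathcal B_n(y)$. It is $k$-connected, and $gT(y) = T(gy)$. Any finite chain in $T(y)$ lies in $T(y')$ for all $y'$ near $y$.

We construct augmentation-preserving chain maps $\alpha_y : C_j(U) \to C_j(T(y))$ in degrees $j \leq k$. They will satisfy $\alpha_{gy}(gc) = g\alpha_y(c)$, and $y \mapsto \alpha_y(c)$ will be locally constant for each $c$. Let $e$ be a basis cell of $C_j(U)$. If $j = 0$, choose a vertex of $T(y)$. If $j > 0$, choose a chain in $T(y)$ with boundary $\alpha_y(\partial e)$. The same choice works near $y$, so by compactness we can make it constant on the pieces of a finite clopen partition of $U$. This defines $\alpha_y(e)$, and we put $\alpha_y(ge) := g \alpha_{g^{-1}y}(e)$.

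The same procedure, using exactness of $C_*(U)$, gives maps $h_y : C_j(U) \to C_{j+1}(U)$ for $j \leq k$. They are equivariant and locally constant in the same sense, and
$$\mathrm{id} - \beta \alpha_y = \partial h_y + h_y \partial.$$
As $e$ ranges over a basis of $C_k(U)$ and $y$ over $U$, only finitely many cycles $\partial h_y(e)$ occur. Let $M$ be generated by these, and by the cycles $\beta(\partial e')$ for representatives $e'$ of the non-exceptional orbits of $(k+1)$-cells of $T$.

Now take $z \in \mathcal Z(U)$ and $y \in U$. We have $z = \beta \alpha_y z + \partial h_y z$, and $\partial h_y z \in M$. The cycle $\alpha_y z$ bounds a chain in $T(y)$. Each cell of that chain is either a translate of one of the $e'$, or the translate of an exceptional cell over $B_i$ by some $g$ with $y \in gV_i$. Applying $\beta \partial$ to the chain gives the required expression.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Finf}]
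By Proposition \ref{prop:fp} the induction starts at $k = 2$. We must show that $\mathcal Z(U)$ is finitely generated.

\emph{Step 1: avoiding two points.} Apply Lemma \ref{lem:avoid} to $U$, and then to each $U \setminus V_i$. The second application gives sets $V_{ij} \subsetneq U \setminus V_i$, maps $\iota_{ij}$ and modules $M_i$. Enlarge $M$ so that it contains every $\iota_i(M_i)$. Let $\mathcal P$ be the finite set of pairs $(V_i, \iota_i)$ and $(V_i \cup V_{ij}, \iota_i \iota_{ij})$. We claim that for all $y, y' \in U$,
\begin{equation}
\label{eq:two}
\mathcal Z(U) = M + \sum_{(V,\iota) \in \mathcal P} \; \sum_{g :\; y, y' \in gV} g \, \iota \mathcal Z(U \setminus V).
\end{equation}
Consider a term $g \iota_i z$ with $y \in gV_i$. If $y' \in gV_i$, it already has the required form. Otherwise, decompose $z$ using the point $g^{-1} y' \in U \setminus V_i$. Modulo $M$, this gives terms $g g' \iota_i \iota_{ij} z'$ with $g' \in S(U \setminus V_i)$ and $y' \in gg'V_{ij}$. Since $g'$ fixes $V_i$, we also have $y \in gg'V_i$. This proves \eqref{eq:two}.

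\emph{Step 2: the action is trivial modulo $M$.} Let $(V,\iota) \in \mathcal P$ and $s \in S(V)$. Since $s$ commutes with $S(U \setminus V)$, the map $s\iota$ is another comparison map. So there is an $S(U \setminus V)$-equivariant chain homotopy $h$ between the two, and
$$(s - 1) \iota \mathcal Z(U \setminus V) \subseteq \partial h \big(C_k(U \setminus V)\big).$$
The right side lies in a finitely generated submodule of $\mathcal Z(U)$. Each $S(V)$ is finitely generated and $\mathcal P$ is finite. So we can enlarge $M$ once more, keeping it finitely generated, so that $S(V)$ fixes $\iota \mathcal Z(U \setminus V)$ pointwise modulo $M$ for all $(V,\iota) \in \mathcal P$.

Let $z \in \mathcal Z(U)/M$ and $y, y' \in U$. By \eqref{eq:two}, $z$ is a finite sum of elements, each fixed by a group $S(gV)$ with $y, y' \in gV$. Intersecting these finitely many sets gives a clopen $W$ containing $y$ and $y'$ such that $S(W)$ fixes $z$. By Lemma \ref{lem:fragment}, all of $S(U)$ fixes $z$.

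\emph{Step 3: homology.} By Step 2, $\mathcal Z(U)/M$ is a quotient of the coinvariants of $\mathcal Z(U)$. Dimension shifting gives an exact sequence
$$0 \to H_{k+1}(S(U)) \to \mathcal Z(U)_{S(U)} \to C_k(U)_{S(U)}.$$
The left term is finite by Lemma \ref{lem:homology}, and the right term is finitely generated. Hence $\mathcal Z(U)/M$ is finitely generated, and so is $\mathcal Z(U)$. Thus $S(U)$ has type $F_{k+1}$ for every $U$, which completes the induction.
\end{proof}

\subsection{Stable commutator length in $S$}

\begin{proof}[Proof of Theorem \ref{thm:embed}]
We have $G \leq P \leq \Gamma \leq S$. The group $S$ is simple by Proposition \ref{prop:simple}, and has type $F_\infty$ by Proposition \ref{prop:Finf}.

For $s \in S$ and $y \in Y$, fact (a) gives a unique element of $\Gamma$ that agrees with $s$ near $y$. Let $c(s,y)$ be its image under the retraction $\Gamma \to P \to G$. This is locally constant in $y$. It satisfies
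$$c(ss',y) = c(s,s'y) \, c(s',y), \qquad c(g,y) = g \quad (g \in G).$$
Define linear maps from the real bar complex of $S$ to that of $G$, in degrees $1$ and $2$, by
$$[s] \mapsto \int_Y [c(s,y)] \, d\mu(y), \qquad [s \,|\, s'] \mapsto \int_Y [c(s,s'y) \,|\, c(s',y)] \, d\mu(y).$$
Both integrals are finite convex combinations, so these maps do not increase the $\ell^1$-norm. They commute with the boundary because $\mu$ is invariant, and they are the identity on chains in $G$. Hence, for $g \in G = G'$, the norm $\|g^n\|_B$ is the same in $G$ and in $S$. Theorem \ref{thm:bavard} gives $\scl_S(g) = \scl_G(g)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:embed} to the acyclic group $G$ of Proposition \ref{prop:G}. The resulting simple group $S$ has type $F_\infty$, and $\RC = \scl(G) \subseteq \scl(S)$. Since $S$ is finitely presented, $\scl(S) \subseteq \RC$ by \cite{heuer}.
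\end{proof}

\section{Further examples}

By Davis's reflection group trick \cite[Chapter 11]{davis}, every group of type $F$ is a retract of the fundamental group of a closed aspherical manifold. The inclusion of a retract preserves $\scl$, so Theorem \ref{thm:two} has the following consequence.

\begin{corollary}
There is a closed aspherical manifold whose fundamental group has spectrum $\RC$.
\end{corollary}

Our methods do not combine Theorems \ref{thm:main} and \ref{thm:two} in a single group, because the group $S$ contains every finite group. This leaves the following question open.

\begin{question}
Is there a simple group of type $F$ whose spectrum is $\RC$?
\end{question}

\end{document}
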